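\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fh}{\mathfrak h}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Beyond the magic exponent]{Square functions, rigidity and harmonic measure beyond the magic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
David, Engelstein and Mayboroda characterized uniform rectifiability by a Carleson estimate on $\nabla|\nabla D|^2$, where $D$ is a regularized distance with exponent $\alpha$. We show that one component of this vector, the infinity Laplacian of $D$, is enough. So is $LD$, where $L$ is the associated degenerate elliptic operator, unless $\alpha$ has the ``magic'' value $n-d-2$. For this we prove a conjecture of David and Mayboroda: for all other exponents, $LD=0$ only when the underlying measure is flat. The magic exponent is not exceptional for harmonic measure, however. For every $\alpha>0$ and every integer $1\le d<n-1$ we construct a purely unrectifiable $d$-Ahlfors regular set whose harmonic measure is comparable to Hausdorff measure.
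\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In co-dimension one, uniform rectifiability can be recognized from square functions \cite{DS}, from the Riesz transform \cite{NToV} and, up to a connectivity condition, from harmonic measure \cite{AHMMT}. David, Engelstein and Mayboroda \cite{DEM} found that in any co-dimension it can be recognized from the oscillation of the gradient of a regularized distance. They also found one exponent for which this distance is a Green function whatever the set, so that harmonic measure does not detect rectifiability. They expected that exponent to be exceptional. In this paper we weaken the hypothesis of their characterization, and we show that the exponent is exceptional for the Green function but not for harmonic measure.

Throughout, $0<d<n$, and $\mu$ is a $d$-Ahlfors regular measure on $\R^n$ with support $E$:
\[
C_0^{-1}r^d\le\mu(B(Q,r))\le C_0r^d\qquad\text{for } Q\in E,\ r>0.
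\]
We do not assume that $d$ is an integer. Set $\Omega=\R^n\setminus E$ and $\delta=\dist(\cdot,E)$. We call $\mu$ \emph{flat} if it is a multiple of $\mathcal H^d$ on a $d$-plane. A measure on $\Omega$ is a \emph{Carleson measure} if it gives mass at most $Cr^d$ to each $B(Q,r)$, $Q\in E$. A set $Z\subset\Omega$ is a \emph{Carleson set} if $\mathbf 1_Z\delta^{d-n}dX$ is a Carleson measure. Uniform rectifiability is meant in the sense of \cite{DS}.

\subsection{Regularized distances and rectifiability}
For $\alpha>0$ and $X\in\Omega$, let
\[
R_\alpha(X)=\int|X-Y|^{-d-\alpha}d\mu(Y),\qquad D=R_\alpha^{-1/\alpha},\qquad L=-\operatorname{div}D^{d+1-n}\nabla .
\]
Then $D$ is real analytic and $D\simeq\delta$. Put $F=\delta\,|\nabla|\nabla D|^2|$. The main theorem of \cite{DEM} (Theorems 1.4 and 4.1 there) says that $E$ is uniformly rectifiable if and only if $F^2\delta^{d-n}dX$ is a Carleson measure, and that it suffices for each $\{F>\varepsilon\}$ to be a Carleson set. Engelstein, Jeznach and Mayboroda \cite{EJM} extended this to other kernels, still using the full gradient of $|\nabla D|^2$.

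We work instead with either of the two scalar functions
\[
T=D\,\nabla D\cdot\nabla|\nabla D|^2=2D\,\Delta_\infty D,\qquad
\cE=\frac{d+\alpha}{\alpha}D^{\alpha+2}R_{\alpha+2}-|\nabla D|^2 .
\]
Comparing $\Delta R_\alpha=(d+\alpha)(d+\alpha+2-n)R_{\alpha+2}$ with $\Delta(D^{-\alpha})$ gives
\begin{equation}\label{LD}
D^{n-d}LD=(d+\alpha+2-n)\,\cE .
\end{equation}
In particular $LD=0$ for every $\mu$ when $\alpha$ has the \emph{magic} value $n-d-2$.

\begin{thm}\label{tUR}
Let $0<d<n$ and $\alpha>0$, and let $H$ be either $T$ or $\cE$. The following are equivalent.
\begin{enumerate}
\item[(a)] $d$ is an integer and $E$ is uniformly rectifiable.
\item[(b)] $H^2\delta^{d-n}dX$ is a Carleson measure.
\item[(c)] $\{|H|>\varepsilon\}$ is a Carleson set for every $\varepsilon>0$.
\end{enumerate}
\end{thm}

Since $|T|\le CF$, the implication (c)$\Rightarrow$(a) for $T$ contains the corresponding result of \cite{DEM}. Only the derivative of $|\nabla D|$ along the gradient lines of $D$ has to be controlled. There is also a qualitative version, to be compared with \cite[Theorem 1.5]{DEM}.

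\begin{thm}\label{tNT}
In the same setting, $d$ is an integer and $E$ is rectifiable if and only if, for $\mu$-almost every $Q$, $H$ tends to $0$ at $Q$ in every cone $\{X:\delta(X)\ge\kappa|X-Q|\}$, $\kappa>0$.
\end{thm}

Both results rest on the following rigidity theorem.

\begin{thm}\label{tRig}
Let $0<d<n$ and $\alpha>0$. If $T\equiv0$ on $\Omega$, or if $\cE\equiv0$ on $\Omega$, then $d$ is an integer and $\mu$ is flat. In particular, when $\alpha\ne n-d-2$, we have $LD=0$ on $\Omega$ if and only if $\mu$ is flat.
\end{thm}

For $d<n-1$ the last statement is the property $\Upsilon_{\rm flat}$ conjectured by David and Mayboroda \cite{DM1}. Perstneva \cite{Pe} gave evidence for it by studying perturbations of flat measures. (For $d\ge n-1$ we assume the equation on all of $\R^n\setminus E$, and do not treat one-sided domains.)

\subsection{The Green function and harmonic measure}
Now let $d<n-1$. The \emph{Green function with pole at infinity} is the positive solution $G$ of $LG=0$ that is continuous on $\R^n$, vanishes on $E$, and has $|\nabla G|^2\delta^{d+1-n}\in L^1_{loc}(\R^n)$. It exists and is unique up to a constant factor; see \cite[Lemma 6.5]{DEM} and \cite[Section 2]{DM1}. The \emph{harmonic measure with pole at infinity} $\omega$ is given by
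\begin{equation}\label{omega}
\int\varphi\,d\omega=-\int D^{d+1-n}\nabla G\cdot\nabla\varphi\,dX,\qquad\varphi\in C_c^\infty(\R^n).
\end{equation}
A set $\mathcal B\subset E\times(0,\infty)$ satisfies a \emph{packing condition} if $\int_{B(Q_0,r_0)}\int_0^{r_0}\mathbf 1_{\mathcal B}\frac{dr}{r}d\mu\le Cr_0^d$ for all $Q_0\in E$ and $r_0>0$. Following \cite{DM1}, say that $G$ is \emph{prevalently close to $D$} if, for all $\varepsilon,M>0$, the pairs $(Q,r)$ for which no $c>0$ satisfies $|D-cG|\le\varepsilon r$ on $B(Q,Mr)$ obey a packing condition. It is proved in \cite{DM1} that uniform rectifiability implies this property, and that the converse holds if $\Upsilon_{\rm flat}$ does. The converse is now unconditional.

\begin{cor}\label{cG}
Let $d<n-1$ and $\alpha\neq n-d-2$. Then $G$ is prevalently close to $D$ if and only if $d$ is an integer and $E$ is uniformly rectifiable.
\end{cor}

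When $E$ is uniformly rectifiable, harmonic measure is $A_\infty$ with respect to $\mu$, for every $\alpha$ and $\mu$ \cite{DM2,Fe}. The converse fails for the magic exponent \cite[Theorem 6.7]{DEM}, which exists only when $d<n-2$. One might hope that Theorem \ref{tRig} restores it for the other exponents. It does not.

\begin{thm}\label{tHM}
For every $0<d<n-1$ and every $\alpha>0$ there is a $d$-Ahlfors regular measure $\mu$ whose harmonic measure $\omega$ is a constant multiple of $\mu$. When $d$ is an integer, its support can be taken purely unrectifiable.
\end{thm}

Here $\mu$ is comparable to $\mathcal H^d|_E$; we do not claim that they are equal. For the Laplacian in the plane, regular Cantor sets with $\omega\simeq\mathcal H^s$ were constructed by David, Jeznach and Julia \cite{DJJ} for small $s$, and by Cai, Jeznach and Tolsa \cite{CJT}, with a circular Cantor construction, for all $0<s<1$. Our example is in their spirit, but the operator depends on the set and integer dimensions are allowed. It is found with the Borsuk--Ulam theorem for binary trees of Gromov \cite{Gr} and Memarian \cite{Me}.

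\section{Compactness and the direct estimates}

From now on,
\[
k=n-d,\qquad m=d+\alpha,\qquad g=|\nabla D|^2 .
\]
We use two facts from \cite{DEM}. The first is Corollary 3.2 there:
\begin{equation}\label{const}
\text{if $g$ is locally constant on $\Omega$, then $d$ is an integer and $\mu$ is flat.}
\end{equation}
(The constants are automatically positive, since $D$ is positive on $\Omega$ and tends to $0$ on $E$.)

The second is compactness; see \cite[Lemma 5.1]{DEM} and its proof. Suppose that the $\mu_j$ have the same constant $C_0$ and that their supports meet a fixed ball. Then a subsequence converges weakly to a measure with constant $C_0$, and the supports converge locally in Hausdorff distance. Moreover each $R_\beta$, $\beta>0$, converges in $C^\infty_{loc}$ away from the limit support.

The functions $g$, $T$, $\cE$ are invariant under translations and under the dilations $\mu\mapsto r^{-d}\mu(r\,\cdot)$, and any pair $(\mu,X)$ can be normalized so that $X=0$ and $\delta(0)=1$. Thus, if $\cK$ is a weakly closed invariant class of measures with constant $C_0$, \emph{every continuous invariant function of the pair $(\mu,X)$, $\mu\in\cK$, attains its extrema.}

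\begin{proof}[Proof of (a)$\Rightarrow$(b)$\Rightarrow$(c) in Theorem \ref{tUR}]
The second implication is Chebyshev's inequality. For $T$, the first follows from $|T|\le CF$ and \cite[Theorem 2.1]{DEM}.

For $\cE$, let $\mathfrak a(y,r)$ be Tolsa's normalized Wasserstein distance from $\mu$ to flat measures in $B(y,r)$. These numbers are bounded, and (a) implies that $\int_{B(Q,r_0)}\int_0^{r_0}\mathfrak a^2\frac{dr}r d\mu\le Cr_0^d$ \cite{To}. The proof of \cite[Theorem 2.1]{DEM} provides, for each $X$, a flat measure $\nu$ independent of $\beta$, such that $R_{\nu,\beta}(X)\simeq\delta(X)^{-\beta}$ and
\[
|\nabla^iR_{\mu,\beta}-\nabla^iR_{\nu,\beta}|(X)\le C\delta(X)^{-\beta-i}\sum_{l\ge0}2^{-\beta l}\mathfrak a(y,2^{l+6}\delta(X))
\]
for $i=0,1$ and $y\in E\cap B(X,16\delta(X))$. Now $\cE$ is a smooth function of $R_\alpha$, $\nabla R_\alpha$ and $R_{\alpha+2}$, and it vanishes for $\nu$. By Cauchy--Schwarz,
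\[
\cE(X)^2\le C\sum_{l\ge0}2^{-\alpha l}\mathfrak a(y,2^{l+6}\delta(X))^2 .
\]
Average in $y$ and integrate over $B(Q,r_0)$ against $\delta^{-k}dX$. By Fubini, the $l$-th term contributes at most $C2^{-\alpha l}(1+l)r_0^d$, and (b) follows.
\end{proof}

\section{$\mu$ is flat when $\Delta_\infty D=0$}

The computation below is of Bernstein type, like the one used by Evans \cite{Ev} for smooth infinity harmonic functions. With the weight $D^2$, the unfavorable terms cancel exactly.

\begin{proof}[Proof of Theorem \ref{tRig} when $T\equiv0$]
Write $\xi=\nabla g$, $\zeta=|\xi|^2$ and $\mathbf A=\nabla^2D$, so that $\xi=2\mathbf A\nabla D$. Maximize $D^2\zeta$ over all pairs $(\mu,X)$ such that $\mu$ has constant $C_0$ and $T\equiv0$. By \eqref{const}, it is enough to show that the maximum is $0$. Suppose that it is positive, and work with a maximizing pair.

Let a dot denote the derivative $\nabla D\cdot\nabla$. We have $\dot D=g$ and $\dot g=\nabla D\cdot\xi=0$. Differentiating $\nabla D\cdot\xi=0$ and $\xi=2\mathbf A\nabla D$ gives $\dot\xi=-\mathbf A\xi$ and $\dot{\mathbf A}=\frac12\nabla^2g-\mathbf A^2$. Hence
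\[
\dot\zeta=-2\mathbf A\xi\cdot\xi,\qquad\ddot\zeta=6|\mathbf A\xi|^2-\tfrac12\xi\cdot\nabla\zeta .
\]
At the maximum, $\nabla\zeta=-2\zeta\nabla D/D$. So $\xi\cdot\nabla\zeta=0$ and $\dot\zeta=-2g\zeta/D$, and
\[
0\ge(D^2\zeta)^{\cdot\cdot}=2g^2\zeta+4Dg\dot\zeta+D^2\ddot\zeta=6\big(D^2|\mathbf A\xi|^2-g^2\zeta\big).
\]
The vectors $\xi$ and $\nabla D$ are nonzero and orthogonal, with $\mathbf A\xi\cdot\xi=g\zeta/D$ and $\mathbf A\xi\cdot\nabla D=\zeta/2$. Therefore $|\mathbf A\xi|^2\ge g^2\zeta/D^2+\zeta^2/(4g)$, a contradiction.
\end{proof}

\section{$\mu$ is flat when $\cE=0$}

In this section a \emph{solution} is a regular measure for which $\cE\equiv0$. By \eqref{LD}, for every $\alpha>0$ a solution satisfies
\begin{equation}\label{sol}
mR_{\alpha+2}=\alpha D^{-\alpha-2}g,\qquad D\Delta D=(k-1)g .
\end{equation}
In particular $g>0$. We first show that $g$ obeys a maximum principle, which produces flat limits. We then maximize $g$ among points where a solution is almost, but not exactly, flat. A second order expansion around the plane gives a contradiction.

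\subsection{A maximum principle for $|\nabla D|^2$}
Set
\[
\ell(X,Y)=1-\frac{(X-Y)\cdot\nabla D(X)}{D(X)},\qquad
S(X)=\frac{m(m+2)}{\alpha}D(X)^{\alpha+4}\int\frac{\ell(X,Y)^2\,d\mu(Y)}{|X-Y|^{m+4}} .
\]

\begin{lem}\label{lId}
Every solution satisfies
\begin{equation}\label{id}
D^2\Delta g-\frac{\alpha+3k-4}{2}\,D\nabla D\cdot\nabla g=(\alpha+4-k)\,S .
\end{equation}
\end{lem}

\begin{proof}
Let $v=\nabla D/D$. Expanding the square,
\[
\int\frac{\ell^2\,d\mu}{|X-Y|^{m+4}}=R_{\alpha+4}+\frac{2\,v\cdot\nabla R_{\alpha+2}}{m+2}+\frac{\nabla^2R_\alpha(v,v)+mR_{\alpha+2}|v|^2}{m(m+2)} .
\]
By \eqref{sol}, the three quantities $m\,v\cdot\nabla R_{\alpha+2}$, $\nabla^2R_\alpha(v,v)$ and $mR_{\alpha+2}|v|^2$ equal $\alpha D^{-\alpha-4}$ times $T-(\alpha+2)g^2$, $(\alpha+1)g^2-T/2$ and $g^2$, respectively. Thus
\[
S=\tfrac{m(m+2)}{\alpha}D^{\alpha+4}R_{\alpha+4}-(\alpha+2)g^2+\tfrac32T .
\]
Also $\Delta R_{\alpha+2}=(m+2)(\alpha+4-k)R_{\alpha+4}$, while by \eqref{sol}
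\[
\tfrac m\alpha D^{\alpha+4}\Delta R_{\alpha+2}=D^2\Delta g-2(\alpha+2)T+(\alpha+2)(\alpha+4-k)g^2 .
\]
Eliminating $R_{\alpha+4}$ gives \eqref{id}.
\end{proof}

\begin{lem}\label{lMax}
Let $\mu$ be a solution. Suppose that $\alpha+4\ge k$ and $g$ has a local maximum, or that $\alpha+4<k$ and $g$ has a local minimum. Then $d$ is an integer and $\mu$ is flat.
\end{lem}

\begin{proof}
By \eqref{id}, the strong maximum principle and analyticity, $g$ is constant on a component of $\Omega$. If $\Omega$ is connected, which is the case when $k>1$, we apply \eqref{const}. Otherwise $k\le1$, and \eqref{id} shows that $S(X)=0$ for some $X$. Then $E$ lies in the hyperplane $\{\ell(X,\cdot)=0\}$, and equals it because $\Omega$ is disconnected. By symmetry $g$ is constant on both sides, and \eqref{const} applies again.
\end{proof}

Let $\mu$ be a solution, and let $\cK$ be the class of weak limits of its translates and dilates. All elements of $\cK$ are solutions. Taking an extremum of $g$ over $\cK$, we see that
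\begin{equation}\label{flatlimit}
\text{$d$ is an integer and $\cK$ contains a flat measure.}
\end{equation}

\subsection{Measuring the distance from flatness}
For a solution $\mu$, put $c_1=\frac{m(m+2)}{\alpha(\alpha+2)}$ and
\begin{gather*}
e(X)=c_1\delta(X)^2D(X)^\alpha\min_P\int\frac{\dist(Y,P)^2\,d\mu(Y)}{|X-Y|^{m+4}},\\
\cN=e+\delta^2|\nabla\log g|^2+(S/g^2)^2,
\end{gather*}
where $P$ runs over $d$-planes. The minimum is the sum of the $k$ smallest eigenvalues of a covariance matrix, so $\cN$ is continuous in $(\mu,X)$. It is invariant under similarities and under multiplication of $\mu$ by a constant, and it vanishes for flat measures.

We compute in coordinates $X=(x,t)$ and $Y=(y,y')$ in $\R^d\times\R^k$. With an independent variable $r>0$, let $q=|x-y|^2+|y'|^2+r^2$ and
\[
\fh(x,t,r)=\log\Big(r^\alpha\int(q-2t\cdot y')^{-m/2}d\mu(Y)\Big),\qquad h(x,r)=\fh(x,0,r).
\]
We use $\fh$ only where $q-2t\cdot y'\ge q/2$ on $E$. When $t=r\theta$ with $|\theta|=1$, we have $q-2t\cdot y'=|X-Y|^2$. Hence $D=re^{-\fh/\alpha}$ and
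\[
\frac{mR_{\alpha+2}}{R_\alpha}=\frac{\alpha-r\fh_r}{r^2},\qquad
\frac{\nabla R_\alpha}{R_\alpha}=\Big(\nabla_x\fh,\ \nabla_t\fh-\frac{\alpha-r\fh_r}{r}\theta\Big).
\]
The equation $\cE=0$ says that $\alpha mR_\alpha R_{\alpha+2}=|\nabla R_\alpha|^2$. So, on $|t|=r$,
\begin{gather}
(\alpha-r\fh_r)\,\Lambda=r^2\big(|\nabla_x\fh|^2+|\nabla_t\fh|^2\big),\qquad\text{where }\Lambda=r\fh_r+2t\cdot\nabla_t\fh,\label{E}\\
\log g=-\tfrac2\alpha\fh+\log\big(1-r\fh_r/\alpha\big).\label{logg}
\end{gather}

Let $\cL_\beta=\Delta_x+\partial_r^2+\frac{1-\beta}r\partial_r$. Direct computations give
\begin{gather}
r^{-1}\partial_r\,\cL_\beta=\cL_{\beta-2}\,r^{-1}\partial_r,\label{comm}\\
\cL_\beta\big(r^\beta q^{-\frac{d+\beta}2}\big)=-(d+\beta)(d+\beta+2)\,r^\beta|y'|^2q^{-\frac{d+\beta}2-2}.\label{ker}
\end{gather}
Define functions of $(x,r)$ by $w=e^h$ and
\[
Z=\tfrac m\alpha r^{\alpha+2}\int y'q^{-\frac m2-1}d\mu,\qquad
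\mathbf M=c_1r^{\alpha+4}\int y'\otimes y'\,q^{-\frac m2-2}d\mu,\qquad M=\tr\mathbf M .
\]
By \eqref{ker}, with $\nabla h$ the gradient in $(x,r)$,
\begin{equation}\label{Lh}
\cL_\alpha h+|\nabla h|^2=-\alpha(\alpha+2)\frac{M}{wr^4}.
\end{equation}

\begin{lem}\label{lGron}
Let $f_1=\alpha h_r/r-|\nabla h|^2$ and $f_2=\cL_0h$. Let $K\subset\{r>0\}$ be compact and convex, with $|\nabla h|\le C'$ on $K$. Then, with $C$ depending only on $K$, $C'$, $d$ and $\alpha$,
\[
\max_K|\nabla h|\le C\Big(\min_K|\nabla h|+\|f_1\|_{C^2(K)}^{1/2}+\|f_2\|_{C^1(K)}^{1/2}\Big).
\]
\end{lem}

\begin{proof}
By \eqref{comm}, $\cL_{-2}|\nabla h|^2=\alpha r^{-1}\partial_rf_2-\cL_{-2}f_1$. On the other hand,
\[
\cL_{-2}|\nabla h|^2=2|\nabla^2h|^2+2h_r^2/r^2+2\nabla h\cdot\nabla f_2+4r^{-1}\nabla h\cdot\nabla h_r .
\]
Thus $|\nabla^2h|\le C\big(|\nabla h|+\|f_1\|_{C^2}^{1/2}+\|f_2\|_{C^1}^{1/2}\big)$ on $K$. Apply Gronwall's inequality along segments.
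\end{proof}

\begin{lem}\label{lZero}
If $\mu$ is a solution and $\cN(X)=0$ for some $X$, then $\mu$ is flat.
\end{lem}

\begin{proof}
Since $e(X)=0$, we may assume that $E\subset P=\R^d\times\{0\}$. Then $\fh=h$ and $M=0$, so \eqref{E} and \eqref{Lh} give $f_1=f_2=0$. Since $S(X)=0$, the affine function $\ell(X,\cdot)$ vanishes on $E$, and hence on its affine span $P$. As $\ell(X,X)=1$, we have $X\notin P$. For $Y\in P$ we compute $\alpha\ell(X,Y)=(x-y)\cdot\nabla_xh+rh_r$, so $\nabla h$ vanishes at $(x,|t|)$. By Lemma \ref{lGron}, $h$ is constant. Then $g$ is constant off $P$, and Lemma \ref{lMax} applies.
\end{proof}

\subsection{Blowing up almost flat solutions}
Let $\mu_j$ be solutions with the same constant $C_0$, and suppose that $\eta_j=\cN(\mu_j,X_j)$ is positive and tends to $0$. We pass to subsequences freely and often omit $j$.

By Lemma \ref{lZero}, the normalized pairs converge to a flat one, and the planes that are optimal for $e(X_j)$ converge to its support. After applying similarities and multiplying the $\mu_j$ by constants, we may assume the following. The optimal plane is $\R^d\times\{0\}$, we have $X_j=(0,\theta_0)$ with $|\theta_0|=1$, and $h(0,1)=0$. Then $\mu_j$ converges to a flat measure on $\R^d\times\{0\}$, and $h\to0$.

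Below, limits and the symbols $O$ and $o$ refer to $C^i$ norms, for every $i$, on compact sets of the variables $(x,r,t)$ or $(x,r,\theta)$ with $r>0$. Statements about $e$, $S$ and $\cN$ refer to uniform norms on such sets.

\begin{lem}\label{lFirst}
Let $z=Z/w$. Then $h$ and $z$ are $O(\sqrt\eta)$, while $h_r$, $z_r$ and $\mathbf M$ are $O(\eta)$. Moreover
\begin{gather}
\fh=h+\frac\alpha{r^2}\,t\cdot z+\frac{\mathbf Qt\cdot t}{2r^4}+o(\eta),\qquad\mathbf Q=\alpha(\alpha+2)\mathbf M-\alpha^2z\otimes z,\label{exp}\\
\log g(x,r\theta)=-\tfrac2\alpha h(x,r)+O(\eta),\label{g1}\\
\cL_{\alpha+2}Z=o(\eta),\qquad\cL_{\alpha+4}M=o(\eta).\label{ZM}
\end{gather}
\end{lem}

\begin{proof}
The supports converge to the plane, so $\sup_{Y\in E_j}|y'|/(1+|Y|^2)\to0$. Consider
\[
\int|y'|^i(1+|Y|^2)^{-\frac m2-i}d\mu_j .
\]
For $i=2$ this is $O(\eta)$, because $e(X_j)\le\eta$. It is then $O(\sqrt\eta)$ for $i=1$ by Cauchy--Schwarz, and $o(\eta)$ for $i\ge3$. Hence $Z=O(\sqrt\eta)$ and $\mathbf M=O(\eta)$, and \eqref{ZM} follows from \eqref{ker}. Taylor's formula in $t$ gives
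\[
e^{\fh}=w+\frac{\alpha}{r^2}\,t\cdot Z+\frac{\alpha(\alpha+2)}{2r^4}\,\mathbf Mt\cdot t+o(\eta),
\]
and \eqref{exp} follows because $w\to1$.

Add the equations \eqref{E} at $t$ and $-t$. The terms that are linear in $z$ cancel, and we get $f_1=O(\eta)$. Then $f_2=O(\eta)$ by \eqref{Lh}. Put $\rho=|\nabla h(0,1)|+\sqrt\eta$, which tends to $0$. Lemma \ref{lGron} and interior estimates for $\cL_0$ give $h=O(\rho)$, and so $\fh=O(\rho)$.

Now \eqref{E} shows that $\Lambda=O(\rho^2)$, while by \eqref{exp}
\begin{equation}\label{Lam}
\Lambda=rh_r+\alpha\,\theta\cdot z_r+\frac{\mathbf Q_r\theta\cdot\theta}{2r}+o(\eta).
\end{equation}
Separating even and odd parts in $\theta$, we find that $h_r$ and $z_r$ are $O(\rho^2)$. Thus $r\fh_r=-2\alpha\,\theta\cdot z/r+O(\rho^2)$, and \eqref{logg} gives $\log g=-\frac2\alpha h+O(\rho^2)$. Since $|\nabla\log g(X_j)|\le C\sqrt\eta$, it follows that $\rho\le C\sqrt\eta+C\rho^2$. Hence $\rho\le C\sqrt\eta$.
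\end{proof}

Along a subsequence, therefore,
\[
h/\sqrt\eta\to\phi(x),\qquad z/\sqrt\eta\to\psi(x),\qquad M/\eta\to M_\infty(x,r).
\]
The functions $\phi$ and $\psi$ do not depend on $r$. They are harmonic on $\R^d$, by $f_2=O(\eta)$ and \eqref{ZM}, and $\phi(0)=0$. Set
\[
b=|\nabla\phi|^2,\qquad p=|\nabla\psi|^2,\qquad U=\frac{M_\infty-|\psi|^2}{r^2}-\frac p{\alpha+2}.
\]
Since $\cL_{\alpha+4}M_\infty=0$ and $\Delta|\psi|^2=2p$,
\begin{equation}\label{PDE}
\cL_{\alpha+4}(r^2U)=-\frac{r^2\Delta p}{\alpha+2}.
\end{equation}

\begin{lem}\label{lN}
At $X=(x,r\theta)$ we have $e/\eta\to U$ and $\cN/\eta\to\cN_\infty:=U+4\alpha^{-2}r^2b$. In particular $U\ge0$ and $\cN_\infty(0,1)=1$.
\end{lem}

\begin{proof}
Let $d\pi=c_1r^{\alpha+4}q^{-\frac m2-2}d\mu$. We have $\delta\to r$, $D\to r$, and $|X-Y|^2/q\to1$ uniformly on $E_j$. So $e=(1+o(1))\,r^{-2}\min_P\int\dist(Y,P)^2d\pi$. Computing with the flat limit,
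\[
\int d\pi\to1,\qquad\int(y-x)\,d\pi\to0,\qquad\int(y-x)\otimes(y-x)\,d\pi\to\frac{r^2}{\alpha+2}I .
\]
We also have the exact formulas
\[
\int y'd\pi=Z-\frac{rZ_r}{\alpha+2},\qquad\int y'\otimes(y-x)\,d\pi=\frac{r^2\nabla_xZ}{\alpha+2},\qquad\int|y'|^2d\pi=M .
\]
The optimal planes are graphs of affine maps whose slopes tend to $0$. Up to a factor $1+o(1)$, the minimum is therefore the least squares residual
\[
\min_{l\text{ affine}}\int|y'-l(y)|^2d\pi=\eta\Big(M_\infty-|\psi|^2-\frac{r^2p}{\alpha+2}\Big)+o(\eta).
\]
This proves that $e/\eta\to U$. The second term of $\cN$ is given by \eqref{g1}. Finally $|\ell(X,Y)|\le C|y'|+C\sqrt\eta\,|X-Y|$, so $S=O(\eta)$ and the third term is negligible.
\end{proof}

The next lemma is where the overdetermined nature of the problem appears. We write
\[
\Theta=h+\frac{\alpha|z|^2}{2r^2},\qquad J=rU_r+2U .
\]

\begin{lem}\label{lODE}
We have
\begin{equation}\label{Theta}
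\frac{\Theta_r}{\eta r}\to\frac b\alpha-\frac{\alpha(\alpha+2)}{2k}\frac J{r^2},\qquad
\frac{\cL_\alpha\Theta}\eta\to-b-\alpha(\alpha+2)\frac U{r^2},
\end{equation}
and
\begin{equation}\label{form}
U=A(x)r^2+A'(x)r^4+B(x)r^\lambda,\qquad A=\frac{|\nabla^2\psi|^2}{2\alpha(\alpha+2)},\qquad\lambda=\frac{2(k+\alpha)}{k-\alpha}.
\end{equation}
Here $A'$ is a constant multiple of $\Delta b$, and $A'r^4$ is replaced by $A'r^4\log r$ if $\lambda=4$. The term $Br^\lambda$ is absent if $\alpha\ge k$, and $\lambda>2$ otherwise.
\end{lem}

\begin{proof}
Let a bar denote the average over $\theta\in S^{k-1}$, so that $\overline{\theta\otimes\theta}=I/k$. By \eqref{E} and \eqref{exp},
\begin{equation}\label{Lambar}
\overline\Lambda/\eta\to\frac{r^2b}\alpha+\frac{\alpha p}k+\frac{\alpha|\psi|^2}{r^2}.
\end{equation}
By \eqref{Lam}, $\overline\Lambda=rh_r+\frac{\alpha(\alpha+2)}{2kr}M_r+o(\eta)$. Also $\partial_rM_\infty/r=J+\frac{2p}{\alpha+2}$. Together these give the first limit in \eqref{Theta}. The second follows from \eqref{Lh} and
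\[
\cL_\alpha(r^{-2}|\psi|^2)=2pr^{-2}+2(\alpha+2)|\psi|^2r^{-4}.
\]

By \eqref{comm}, applying $\cL_{\alpha-2}$ to the first limit gives the same result as applying $r^{-1}\partial_r$ to the second. To compute, note that $J=r^{-1}\partial_r(r^2U)$. So \eqref{comm} and \eqref{PDE} give $\cL_{\alpha+2}J=-2\Delta p/(\alpha+2)$. Moreover $\cL_{\alpha-2}(r^{-2}J)=r^{-2}\cL_{\alpha+2}J+2\alpha r^{-4}J$. We obtain
\[
\frac{\Delta b}\alpha+\frac{\alpha\Delta p}{kr^2}-\frac{\alpha^2(\alpha+2)}{kr^4}J=-\frac{\alpha(\alpha+2)}{r^4}(rU_r-2U),
\]
which is the ordinary differential equation
\[
(\alpha-k)\,rU_r+2(\alpha+k)\,U=\frac{\Delta p}{\alpha+2}\,r^2+\frac{k\,\Delta b}{\alpha^2(\alpha+2)}\,r^4 .
\]
Since $\Delta p=2|\nabla^2\psi|^2$, its solutions are \eqref{form}, with no last term when $\alpha=k$. If $\alpha>k$, then $\lambda<-2$, and the coefficient of $r^\lambda$ in \eqref{PDE} gives
\begin{equation}\label{B}
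(\lambda+2)(\lambda-\alpha-2)B=0 .
\end{equation}
So $B=0$ in that case.
\end{proof}

\subsection{End of the proof of Theorem \ref{tRig}}
Suppose that $\mu$ is a solution that is not flat, and let $\cK$ be as in \eqref{flatlimit}. By Lemma \ref{lZero}, $\cN(\mu,\cdot)>0$. For small $\eta>0$ we choose a pair in $\cK$ as follows.

\emph{Case I: $\alpha+4\ge k$.} Maximize $g$ over the pairs with $\cN\ge\eta$. At the maximizer $\cN=\eta$. Otherwise $g$ would have a local maximum, and the measure would be flat by Lemma \ref{lMax}.

\emph{Case II: $\alpha+4<k$.} Maximize $g$ over the pairs with $\cN=\eta$. There are such pairs, because $\Omega$ is connected and $\inf\cN(\mu,\cdot)=0$ by \eqref{flatlimit}.

Let $\eta=\eta_j\to0$, and apply the previous subsection to the chosen pairs $(\mu_j,X_j)$. For each of these measures,
\begin{equation}\label{ext}
g(X)\le g(X_j)\quad\text{whenever }\cN(X)=\eta,\text{ and in Case I whenever }\cN(X)\ge\eta.
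\end{equation}

\medskip\noindent\textbf{Step 1: $\phi=0$.}
For $x$ near $0$ we have $\cN_\infty(x,1)>0$. By \eqref{form}, the nonnegative function $\cN_\infty(x,\cdot)$ then tends to $0$ at $0$ and to $+\infty$ at infinity. So for large $j$ there is a point $(x,r_j\theta_0)$ where $\cN=\eta$, with $r_j$ in a fixed compact subset of $(0,\infty)$. By \eqref{ext} and \eqref{g1}, $\phi(x)\ge0=\phi(0)$. As $\phi$ is harmonic, it vanishes. Hence $b=0$ and
\[
\cN_\infty=U=Ar^2+Br^\lambda,\qquad A(0)+B(0)=1 .
\]
We have $A\ge0$, and also $B\ge0$, because $U\ge0$ for large $r$.

\medskip\noindent\textbf{Step 2: the second order term of $g$.}
Let $\Gamma(x,r)$ be the average of $\log g(x,r\theta)$ over $\theta$. By \eqref{logg},
\[
\log g=-\tfrac2\alpha\fh-\tfrac1\alpha\big(\Lambda-2t\cdot\nabla_t\fh\big)-\tfrac2{r^2}(\theta\cdot z)^2+o(\eta).
\]
By \eqref{exp}, up to $o(\eta)$, the averages of $\fh$ and $t\cdot\nabla_t\fh$ are $h+\frac{\tr\mathbf Q}{2kr^2}$ and $\frac{\tr\mathbf Q}{kr^2}$. Using \eqref{Lambar}, we get
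\begin{align*}
\Gamma&=-\frac2\alpha h+\frac{\tr\mathbf Q}{\alpha kr^2}-\eta\Big(\frac pk+\frac{|\psi|^2}{r^2}+\frac{2|\psi|^2}{kr^2}\Big)+o(\eta)\\
&=-\frac2\alpha\Theta+\eta\,\frac{\alpha+2}kU+o(\eta).
\end{align*}
Then \eqref{Theta} gives $r\Gamma_r/\eta\to\frac{2(\alpha+2)}k(rU_r+U)$. In other words,
\begin{equation}\label{V}
\partial_r(\Gamma/\eta-V)\to0,\qquad\text{where }V=\frac{2(\alpha+2)}k\Big(\frac32Ar^2+\frac{\lambda+1}\lambda Br^\lambda\Big)\ge0 .
\end{equation}
It also gives
\[
\Delta_x(\Gamma/\eta-V)\to2(\alpha+2)\frac U{r^2}+\cL_\alpha\Big(\frac{\alpha+2}kU-V\Big).
\]
By \eqref{V} this limit does not depend on $r$. We evaluate it by letting $r\to0$, and find
\begin{equation}\label{Lap}
\Delta_x(\Gamma/\eta-V)\to\frac{2(\alpha+2)(k+2\alpha-4)}k\,A .
\end{equation}
Finally, \eqref{g1} provides a constant $C_1$ such that $\log g(X_j)\le\Gamma(0,1)+C_1\eta$ for large $j$.

\medskip\noindent\textbf{Step 3: Case I.}
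For $r>1$ we have $\cN_\infty(0,r)>1$. So \eqref{ext} gives $\Gamma(0,r)\le\Gamma(0,1)+C_1\eta$ for large $j$. By \eqref{V}, $V(0,r)\le V(0,1)+C_1$ for all $r>1$. This is impossible, because $A(0)+B(0)=1$.

\medskip\noindent\textbf{Step 4: Case II.}
The weights that define $e$ at $(x,\theta_0)$ and at $X_j$ are comparable, with a constant that depends on $x$ but not on $j$. Hence $U(x,1)>0$ for every $x$. The equation $U(x,r)=1$ therefore has a unique solution $r(x)$, which is continuous in $x$.

For each $\theta$ there is $r'=r(x)+o(1)$ such that $\cN(x,r'\theta)=\eta$. Also $\partial_r\log g=O(\eta)$, by Lemma \ref{lFirst}. So \eqref{ext} gives $\Gamma(x,r(x))\le\Gamma(0,1)+C_1\eta+o(\eta)$, locally uniformly in $x$. By \eqref{V}, the functions
\[
u_j(x)=\frac{\Gamma(x,1)-\Gamma(0,1)}\eta-V(x,1)
\]
satisfy $u_j\le C_1+o(1)$ locally uniformly, and $u_j(0)=-V(0,1)$. By \eqref{Lap}, $\Delta u_j\to cA$ with $c>0$, since $k>4$.

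The function $A$ is nonnegative and subharmonic. If it is not identically zero, its means on large spheres are bounded below by a positive constant. The mean of $u_j$ on $\{|x|=s\}$ then converges to a number that tends to $+\infty$ with $s$, which contradicts the upper bound. So $A\equiv0$. Then $\Delta p=0$ and $U=Br^\lambda$, and \eqref{PDE} gives \eqref{B}. But $\lambda=\alpha+2$ only when $\alpha+4=k$. Thus $B\equiv0$, which contradicts $A(0)+B(0)=1$.

We conclude that every solution is flat. The last assertion of Theorem \ref{tRig} follows from \eqref{LD} and the fact that $\cE=0$ for flat measures. \qed

\section{From weak estimates to rectifiability}

With Theorem \ref{tRig} in place of \eqref{const}, we can follow the scheme of \cite[Sections 4 and 5]{DEM}. Call $(Q,r)\in E\times(0,\infty)$ \emph{$\tau$-flat} if $d$ is an integer and there is a $d$-plane $P$ such that each of $E\cap B(Q,r)$ and $P\cap B(Q,r)$ lies within $\tau r$ of $P$ and $E$, respectively. Suppose that, for each $\tau>0$, the pairs that are not $\tau$-flat satisfy a packing condition. Then $d$ is an integer, since the set of all pairs satisfies no packing condition. Moreover $E$ is uniformly rectifiable, by the bilateral weak geometric lemma \cite[Theorem I.2.4]{DS}.

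\begin{proof}[Proof of (c)$\Rightarrow$(a) in Theorem \ref{tUR}]
Let $W_\varepsilon(Q,r)=\{X\in B(Q,r/\varepsilon):\delta(X)\ge\varepsilon r\}$. Given $\tau$, there is $\varepsilon>0$ such that $(Q,r)$ is $\tau$-flat whenever $|H|\le2\varepsilon$ on $W_\varepsilon(Q,r)$. Indeed, otherwise we rescale a sequence of counterexamples with $\varepsilon\to0$ and obtain a limit with $H\equiv0$. That limit is flat by Theorem \ref{tRig}, a contradiction.

Let $Z_\varepsilon=\{|H|>\varepsilon\}$. If $(Q,r)$ is not $\tau$-flat, then $|H|>2\varepsilon$ somewhere in $W_\varepsilon(Q,r)$. Since $|\nabla H|\le C/\delta$, the set $Z_\varepsilon\cap W_{\varepsilon/2}(Q,r)$ contains a ball of radius $c_\varepsilon r$. Hence
\[
1\le C_\varepsilon r^{-d}\int_{Z_\varepsilon\cap W_{\varepsilon/2}(Q,r)}\delta^{-k}dX .
\]
For fixed $X$, the integral of $r^{-d-1}dr\,d\mu(Q)$ over the pairs with $X\in W_{\varepsilon/2}(Q,r)$ is at most $C_\varepsilon$. The packing condition follows from Fubini's theorem and (c).
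\end{proof}

\begin{proof}[Proof of Corollary \ref{cG}]
Only the direction that is conditional in \cite{DM1} needs proof. Given $\tau$, if $\varepsilon$ and $1/M$ are small enough, then $|D-cG|\le\varepsilon r$ on $B(Q,Mr)$ forces $(Q,r)$ to be $\tau$-flat. Otherwise we rescale counterexamples and obtain solutions of $L_ju=0$ that converge locally uniformly to the function $D$ of a limit measure. The coefficients converge smoothly, so $LD=0$, and the limit is flat by Theorem \ref{tRig}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tNT}]
By compactness, $H$ tends to $0$ in every cone at $Q$ if and only if $H\equiv0$ for every blow-up limit of $\mu$ at $Q$. By Theorem \ref{tRig}, this means that all these limits are flat. For a regular measure, that happens at almost every point if and only if $E$ is rectifiable \cite[Theorem 16.5]{Ma}.
\end{proof}

\section{Harmonic measure for every $\alpha$}

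We now prove Theorem \ref{tHM}, so $d<n-1$. The only analytic input is that harmonic measure depends continuously on $\mu$; compare \cite[Section 2]{DM1}.

\begin{lem}\label{lCont}
Suppose that $\mu_j\to\mu$ weakly, with uniform regularity constants. Normalize the Green functions by $G_j(X_0)=G(X_0)=1$, for some $X_0\notin E$. Then $\omega_j\to\omega$ weakly.
\end{lem}

\begin{proof}
The Harnack, H\"older and Caccioppoli estimates of \cite{DFM}, in the interior and at the boundary, have constants that depend only on $n$, $d$, $\alpha$ and the regularity constant. As in the proof of \cite[Lemma 6.5]{DEM}, they show that on each ball the $G_j$ are uniformly bounded and uniformly H\"older continuous, with $\int|\nabla G_j|^2\delta_j^{1-k}\le C$.

Any subsequential limit is thus a positive solution of $Lu=0$ that vanishes on $E$ and has locally finite energy. By uniqueness it is $G$. The convergence is smooth away from $E$. By Cauchy--Schwarz, the region $\{\delta_j<\varepsilon\}$ contributes to \eqref{omega} at most
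\[
C\Big(\int_{\{\delta_j<\varepsilon\}\cap\operatorname{supp}\varphi}\delta_j^{1-k}\Big)^{1/2}\le C\varepsilon^{1/2}.
\]
So we may pass to the limit in \eqref{omega}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tHM}]
\textbf{Reduction to $d\le1$.}
Replace $\mu$ by its product with Lebesgue measure on $\R^l$. The co-dimension does not change, and $D$ is multiplied by a constant. So $G$, viewed as independent of the new variables, is still the Green function, and $\omega$ is replaced by a multiple of its product with Lebesgue measure. Taking $l=\lceil d\rceil-1$, we may assume that $0<d\le1$. Then $n\ge2$, and $n\ge3$ if $d=1$.

\medskip\noindent\textbf{A family of sets.}
Let $\lambda=2^{-1/d}\le\frac12$. For $i\ge0$, let $S_i$ be the unit circle in a linear $2$-plane. When $d=1$, let these planes run cyclically through the three coordinate planes of $\R^3$.

Fix $N$, and let $\mathcal T$ be the set of words $I$ in the letters $\pm$ of length $|I|<N$. For $\theta=(\theta_I)$ in the torus $\mathbb T=\prod_{I\in\mathcal T}S_{|I|}$, define
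\[
c_\emptyset=0,\qquad c_{I\pm}=c_I\pm(1-\lambda)\lambda^{|I|}\theta_I,\qquad B_I=B(c_I,\lambda^{|I|}).
\]
The open balls $B_{I+}$ and $B_{I-}$ are disjoint and contained in $B_I$.

Fix a probability measure $\nu$ on $\overline B(0,1/2)$, with barycenter $0$, that is $d$-regular at scales at most $1$. Let $\mu_\theta$ be the sum of the following measures:
\begin{itemize}
\item the images of $2^{-N}\nu$ under $X\mapsto c_I+\lambda^NX$, for $|I|=N$; we call their supports the \emph{leaves};
\item the images of $4^{id}\nu$ under $X\mapsto4^i(X+3e_1)$, for $i\ge0$; these lie outside $B(0,2)$ and only serve to make the support unbounded.
\end{itemize}
The balls of each generation are disjoint and $\mu_\theta(B_I)=\lambda^{d|I|}$. So $\mu_\theta$ is $d$-regular, with a constant independent of $N$ and $\theta$. Let $\omega_\theta$ be its harmonic measure, normalized by $G(-2e_1)=1$.

\medskip\noindent\textbf{Equidistribution.}
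Set $f_I(\theta)=\omega_\theta(B_{I+})-\omega_\theta(B_{I-})$ for $I\in\mathcal T$. Each leaf lies in the concentric half of its ball, so its mass is the integral of a continuous cutoff that moves continuously with $\theta$. By Lemma \ref{lCont}, $f:\mathbb T\to\R^{\mathcal T}$ is continuous. We show that $f$ has a zero, by the argument of \cite{Gr,Me}.

An automorphism $\gamma$ of the rooted binary tree of depth $N$ is described by signs $s_I$, $I\in\mathcal T$: it swaps the two children of $I$ exactly when $s_I=-1$. These automorphisms form a group $\mathcal G$ of order $2^{|\mathcal T|}$. It acts on $\mathbb T$ and on $\R^{\mathcal T}$ by $(\gamma\theta)_{\gamma I}=s_I\theta_I$. The action on $\mathbb T$ is free, as we see by looking at a shortest $I$ with $s_I=-1$.

By induction, $c_{\gamma I}(\gamma\theta)=c_I(\theta)$. Hence $\mu_{\gamma\theta}=\mu_\theta$, and $f$ is equivariant. So $f$ is a section of the vector bundle $(\mathbb T\times\R^{\mathcal T})/\mathcal G$ over the closed manifold $\mathbb T/\mathcal G$, and the rank of this bundle equals the dimension of its base.

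Pick $v_i\in S_i$. The map $\theta\mapsto(\theta_I\cdot v_{|I|})_I$ is also equivariant. It has $2^{|\mathcal T|}$ zeros, all transverse, which form a single orbit. The top Stiefel--Whitney class of the bundle is therefore nonzero, and every continuous section vanishes somewhere. Thus there is $\theta=\theta(N)$ for which \emph{$\omega_\theta$ gives the same mass to all the leaves.}

\medskip\noindent\textbf{Passing to the limit.}
Translate and dilate $\mu_{\theta(N)}$ so that some ball $B_I$ with $|I|=\lfloor N/2\rfloor$ becomes the unit ball. Call the result $\mu_N$. Along a subsequence, $\mu_N$ converges to a regular measure $\mu$. By Lemma \ref{lCont}, the suitably normalized harmonic measures $\omega_N$ converge to $\omega$.

The diameters of the leaves tend to $0$, and the rest of the support goes to infinity. For some $a_N>0$, the measures $\omega_N$ and $a_N\mu_N$ give the same mass to each leaf. Hence $a_N\mu_N\to\omega$ weakly, and $\omega=a\mu$. We have $a>0$, because $\omega(B(Q,r))\simeq r^{d-1}G(X)$ when $X$ is a corkscrew point for $B(Q,r)$ \cite[Lemma 11.78]{DFM}.

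\medskip\noindent\textbf{Pure unrectifiability.}
Let $d=1$, let $Q$ lie in a leaf of $\mu_\theta$, and let $2^{4-N}\le r\le1$. Then $B(Q,r)$ contains a ball $B_I$ of radius at least $r/4$, with $|I|\le N-3$. Suppose that the support of $\mu_\theta$ in $B(Q,r)$ lies within $\varepsilon r$ of a line. Then so do $c_I$, $c_{I+}$, $c_{I++}$ and $c_{I+++}$, because they are barycenters of pieces of $\mu_\theta$. Up to sign, the unit vectors $\theta_I$, $\theta_{I+}$ and $\theta_{I++}$ are then within $C\varepsilon$ of the direction of the line. They lie in three planes that meet only at $0$, so $\varepsilon$ is bounded below by an absolute constant.

This lower bound passes to the limit and holds at all points and scales of $E=\operatorname{supp}\mu$. So $E$ has no tangent line, and $E\times\R^l$ has no tangent $(l+1)$-plane. A regular set has a tangent plane at almost every point of any rectifiable subset. Both sets are therefore purely unrectifiable.
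\end{proof}

For these sets $G\simeq\delta$, by the comparison between $\omega$ and $G$ used above. The proof of \cite[Corollary 6.8]{DEM} then applies with $G$ in place of $D$. It shows that harmonic measure with a finite pole satisfies $\omega^X\simeq\delta(X)^{-d}\mu$ on $B(X,100\,\delta(X))$. In particular, the $A_\infty$ property does not imply rectifiability for any $\alpha>0$, in any co-dimension larger than one.

\begin{thebibliography}{AHMMT}

\bibitem[AHMMT]{AHMMT} J. Azzam, S. Hofmann, J. M. Martell, M. Mourgoglou and X. Tolsa, \emph{Harmonic measure and quantitative connectivity: geometric characterization of the $L^p$-solvability of the Dirichlet problem}, Invent. Math. 222 (2020).

\bibitem[CJT]{CJT} Y. Cai, C. Jeznach and X. Tolsa, \emph{A circular Cantor construction without dimension drop for harmonic measure}, arXiv:2610.15759.

\bibitem[DEM]{DEM} G. David, M. Engelstein and S. Mayboroda, \emph{Square functions, non-tangential limits and harmonic measure in co-dimensions larger than one}, Duke Math. J. 170 (2021); arXiv:1808.08882.

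\bibitem[DFM]{DFM} G. David, J. Feneuil and S. Mayboroda, \emph{Elliptic theory for sets with higher co-dimensional boundaries}, Mem. Amer. Math. Soc. 274 (2021). Numbering as quoted in \cite{DEM}.

\bibitem[DJJ]{DJJ} G. David, C. Jeznach and A. Julia, \emph{Cantor sets with absolutely continuous harmonic measure}, arXiv:2303.02055.

\bibitem[DM1]{DM1} G. David and S. Mayboroda, \emph{Approximation of Green functions and domains with uniformly rectifiable boundaries of all dimensions}, Adv. Math. 410 (2022); arXiv:2010.09793.

\bibitem[DM2]{DM2} G. David and S. Mayboroda, \emph{Harmonic measure is absolutely continuous with respect to the Hausdorff measure on all low-dimensional uniformly rectifiable sets}, Int. Math. Res. Not. (2023).

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Analysis of and on uniformly rectifiable sets}, Amer. Math. Soc., 1993.

\bibitem[EJM]{EJM} M. Engelstein, C. Jeznach and S. Mayboroda, \emph{Non-local distance functions and geometric regularity}, arXiv:2208.07342.

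\bibitem[Ev]{Ev} L. C. Evans, \emph{Estimates for smooth absolutely minimizing Lipschitz extensions}, Electron. J. Differential Equations (1993), no. 3.

\bibitem[Fe]{Fe} J. Feneuil, \emph{Absolute continuity of the harmonic measure on low dimensional rectifiable sets}, J. Geom. Anal. 32 (2022).

\bibitem[Gr]{Gr} M. Gromov, \emph{Isoperimetry of waists and concentration of maps}, Geom. Funct. Anal. 13 (2003).

\bibitem[Ma]{Ma} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

\bibitem[Me]{Me} Y. Memarian, \emph{On Gromov's waist of the sphere theorem}, J. Topol. Anal. 3 (2011).

\bibitem[NToV]{NToV} F. Nazarov, X. Tolsa and A. Volberg, \emph{On the uniform rectifiability of AD-regular measures with bounded Riesz transform operator: the case of codimension 1}, Acta Math. 213 (2014).

\bibitem[Pe]{Pe} P. Perstneva, \emph{On an obstacle to the converse of Dahlberg's theorem in high codimensions}, preprint, 2022.

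\bibitem[To]{To} X. Tolsa, \emph{Uniform rectifiability, Calder\'on--Zygmund operators with odd kernel, and quasiorthogonality}, Proc. Lond. Math. Soc. 98 (2009).

\end{thebibliography}
\end{document}
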